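\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{aspt}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\Xhat}{\hat{X}}
\newcommand{\Rsp}{R^{\mathrm{sp}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\law}{\mathrm{Law}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\err}[1]{\|#1\|_{2,\infty}}

\title{A phase transition for PCA matrix denoising at extensive rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
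\maketitle

\begin{abstract}
Denoising by principal component analysis (PCA) keeps the singular vectors of the data and changes only the singular values. We study when this is the best that can be done if the rank is proportional to the dimension. Each of $n$ clean points in $\reals^d$ is a combination of $r\asymp d$ unknown random directions with independent non-Gaussian coefficients, and is observed in Gaussian noise with standard deviation $\sigma$. We prove that, along subsequences of dimensions, there is a sharp threshold for $n/d$. Below it, an explicit PCA shrinkage rule attains the Bayes risk, also in the uniform error over data points, and no estimator can find the directions. Above it, a positive fraction of the directions can be weakly recovered, and every spectral estimator is strictly suboptimal. For $\sigma\geq1$ the threshold has order $\sigma^{2k}$, where $k$ is the order of the first nonzero cumulant of the coefficients after the variance. The same transition occurs for the symmetric signal $UU^T$. This proves the existence of the denoising--factorization transition predicted by Barbier, Camilli, Ko and Okajima.
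\end{abstract}

\section{Introduction}

High-dimensional data carry noise in every coordinate, so they are usually cleaned before they are analyzed. The standard tool for this step is PCA. Its accuracy is well understood when the clean data span a subspace of fixed dimension. Under a spectral gap condition, Tong, Wang and Wang \cite{TWW} showed that PCA then recovers every data point up to an error $O(\sigma\log n)$, and that an error of order $\sigma$ cannot be avoided. In many data sets, however, the number of latent factors grows with the dimension and the spectrum has no gap. It is then unclear whether PCA is the right tool at all.

Consider $n$ observations
\begin{equation}\label{eq:model}
Z_i=X_i+\xi_i\in\reals^d,\qquad X_i=\sum_{\mu=1}^r U_{i\mu}v_\mu,\qquad \xi_i\sim\calN(0,\sigma^2I_d),\qquad i\in[n].
\end{equation}
In matrix form, $Z=X+E$ with $X=UV^T$ and $V=[v_1,\ldots,v_r]$. The matrices $U$, $V$ and $E$ are independent and unobserved. We let $d\to\infty$ with $n=\lfloor\tau d\rfloor$ and $r/d\to\alpha$, where $\tau,\alpha,\sigma>0$ are fixed. This is called the \emph{extensive-rank} regime.

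\begin{aspt}\label{aspt}
The entries of $U$ are i.i.d.\ from a symmetric law $P$ with bounded support and variance one. The law of $V$ is invariant under multiplication by orthogonal matrices on either side. For a constant $B\geq1$, we have $\|V\|\leq B$ and $\|V\|_F^2\geq r/B$ almost surely.
\end{aspt}

One example of $V$ is a uniformly random orthonormal frame. Another is a dictionary with i.i.d.\ $\calN(0,1/d)$ entries, conditioned on the two norm bounds, which for large $B$ fail with exponentially small probability. We allow $r>d$. Since $P$ is not Gaussian, it has a nonzero cumulant after the second. We write $k$ for the order of the first one. It is even and at least $4$, and $k=4$ for Rademacher or uniform coefficients.

\subsection{PCA shrinkage for denoising}

Let $Z=\hat U\hat\Lambda\hat V^T$ be the singular value decomposition (SVD). We call an estimator \emph{spectral} if it has the form $\hat U\operatorname{diag}(g)\hat V^T$, where the vector $g$ is any function of $\hat\Lambda$. Projection onto the leading principal directions is one example. Without a spectral gap it is better to shrink the singular values gradually. For an odd function $f$, put
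\[
f[Z]=\sqrt d\;\hat U f(\hat\Lambda/\sqrt d)\hat V^T .
\]
We choose $f$ by Stein's unbiased risk estimate, as in \cite{CST}. The divergence of the map $Z\mapsto f[Z]$ is an explicit function of the singular values, given in that paper.

Let $L=\lceil(\log d)^{1/3}\rceil$ and consider the grid $\{j/L:|j|\leq L^2\}$. Let $\calL$ be the set of continuous odd functions that map this grid into itself, are linear between grid points, and are constant beyond $\pm L$. There are $d^{o(1)}$ of them. Each is bounded by $L$ and is $2L^2$-Lipschitz.

\begin{algorithm}
\caption{PCA-shrinkage}\label{alg}
\begin{algorithmic}[1]
\Require Data $Z\in\reals^{n\times d}$, noise level $\sigma$.
\Ensure Denoised data $\Xhat$.
\State Compute the SVD of $Z$.
\State Find $\hat f\in\calL$ minimizing $\|f[Z]-Z\|_F^2+2\sigma^2\dv f[Z]$.
\State Let $\Xhat=\hat f[Z]$.
\end{algorithmic}
\end{algorithm}

Algorithm \ref{alg} is spectral and runs in polynomial time. It does not use $P$, $r$ or the law of $V$.

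\subsection{Our main interest and contribution}

Define the risk of an estimator $\tilde X$ by $R(\tilde X)=\E\|\tilde X-X\|_F^2/(nd)$. Let $\Rsp$ be the smallest risk of a spectral estimator. Let $R^*$ be the Bayes risk, that is, the smallest risk of any estimator, with full knowledge of the model and unlimited computation. Our question is when
\begin{equation}\label{eq:goal}
R(\Xhat)-R^*\to0 .
\end{equation}
A spectral estimator ignores the non-Gaussian shape of $P$. One way to exploit that shape is to learn the directions $v_\mu$ and then denoise each coefficient nonlinearly. The directions are identifiable only up to order and sign, so we measure their recovery by
\[
\rho_n=\sup\ \E\,\frac1r\sum_{\mu=1}^r\max_{\nu\in[r]}|\ip{v_\mu}{\tilde v_\nu}|,
\]
where the supremum is over unit vectors $\tilde v_1,\ldots,\tilde v_r$ computed from $Z$. Our findings are as follows.

\begin{enumerate}
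\item In Section \ref{sec:main}, Theorem \ref{thm:main} shows that a single threshold $\tau_c(\sigma)$ governs both problems. Below it, \eqref{eq:goal} holds and $\rho_n\to0$. Above it, both $\Rsp-R^*$ and $\rho_n$ stay bounded away from zero. So PCA can be beaten exactly when the factors can be partly recovered.
\item In Section \ref{sec:location}, Theorem \ref{thm:location} shows that $0<\tau_c(\sigma)<\infty$ at every noise level, and that $\tau_c(\sigma)\asymp\sigma^{2k}$ for $\sigma\geq1$.
\item In Section \ref{sec:uniform}, we show that below the threshold Algorithm \ref{alg} is also optimal in the uniform error $\err{\Xhat-X}$, including the leading constant.
\item In Section \ref{sec:sym}, Theorem \ref{thm:sym} proves the transition for the symmetric model in which it was predicted \cite{BCKO}. Below the threshold, the Bayes risk is asymptotically the same as for Gaussian factors.
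\end{enumerate}

We do not obtain the exact value of $\tau_c$. We construct it along subsequences of dimensions, and only its bounds are shown to be independent of the subsequence. We also do not address the predictions in \cite{BCKO} that the transition is discontinuous and that beating PCA is computationally hard. Our recovery procedure takes exponential time.

\subsection{Related literature}

Our results connect the theory of PCA with the Bayesian theory of matrix denoising. We discuss the two in turn.

\subsubsection{Comparing with PCA literature}

Perturbation bounds show that PCA has the optimal rate for subspace recovery \cite{CZ} and, up to a logarithmic factor, for the uniform error \cite{TWW}. At fixed rank the best shrinkage rule is known \cite{Nad,GD}. So is the Bayes risk for i.i.d.\ factors \cite{LM,Mio}, and the symmetric formula extends to slowly growing rank \cite{BKR}. In our normalization, a single factor of unit strength becomes visible to PCA at $n/d=\sigma^4$ \cite{BGN}. At extensive rank, Theorem \ref{thm:location} shows that individual factors stay hidden from all estimators until $n/d\asymp\sigma^{2k}\geq\sigma^8$.

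Recovering $V$ is the problem of independent component analysis, whose minimax rates in growing dimension are studied in \cite{AY}. A minimax lower bound shows that the error is not small. To prove \eqref{eq:goal} we need the stronger fact that the correlation with the truth tends to zero.

\subsubsection{Comparing with matrix denoising literature}

At extensive rank, spectral estimators are Bayes-optimal by symmetry when the law of $X$ is rotationally invariant. Their form and risk are studied in \cite{BABP,MKMZ,TEKMZ,PBM}, and non-Gaussian noise is considered in \cite{HCMZY}. Models of the form \eqref{eq:model} with non-Gaussian coefficients are not invariant. They have been studied by non-rigorous methods of statistical physics \cite{KKMSZ,MKMZ}.

Two works are closest to ours. Semerjian \cite{Sem} studied low-degree polynomial estimators of $UU^T$ and conjectured that the denoiser for Gaussian factors remains Bayes-optimal for other factor laws in part of the parameter range. Barbier, Camilli, Ko and Okajima \cite{BCKO} used simulations and mean-field calculations to predict a transition between two phases. In the denoising phase, the risk is universal and a spectral estimator is optimal. In the factorization phase, better denoising is possible and the factors can be estimated. The picture that we prove is theirs. To our knowledge, neither the existence of a denoising phase nor the coincidence of the two thresholds had been proved for non-Gaussian i.i.d.\ factors.

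Several of our tools are borrowed. The expansion of Gaussian likelihood ratios under matching moments is standard, and it produces a similar power of $\sigma$ in multi-reference alignment \cite{BNR}. Searching for non-Gaussian projections is the idea of projection pursuit \cite{DF}. The interpolation in Section \ref{sec:location} is in the style of Guerra \cite{Gue}, and Appendix \ref{app:sym} uses the second moment method of \cite{PWBM}. The main new step is Proposition \ref{prop:loo}. It bounds the failure of rotational invariance by the overlap between two posterior samples of $V$.

\subsection{Notations and standard tools}

For a matrix $A$, we write $A_i$ for its $i$-th row, $\|A\|$ for its operator norm, $\|A\|_F$ for its Frobenius norm, and $\err{A}=\max_i\|A_i\|$. Differential entropy, mutual information and relative entropy are denoted by $h$, $I$ and $\KL$. The constants $C,c>0$ depend only on $(P,B,\alpha)$. The constants $C',c'>0$ and the symbols $O(\cdot)$, $o(\cdot)$ may also depend on $\sigma$ and on the ratios of sample sizes to $d$. For matrices $V,W$ with columns $v_\mu,w_\nu$, the \emph{overlap} is
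\[
\Theta(V,W)=\sum_{\mu,\nu\in[r]}\ip{v_\mu}{w_\nu}^k .
\]
If $\|V\|,\|W\|\leq B$, then $\sum_\nu\ip{v_\mu}{w_\nu}^2\leq B^4$, and so
\begin{equation}\label{eq:thetamax}
0\leq\Theta(V,W)\leq C\sum_\mu\max_\nu|\ip{v_\mu}{w_\nu}|\leq Cr .
\end{equation}

We use the Gaussian logarithmic Sobolev inequality and the following known facts.

\begin{itemize}
\item[(T1)] Let $O$ be Haar distributed on $SO(m)$, and let $\partial_{ij}$ be the derivative along rotations of the $(i,j)$ coordinate plane. Every smooth positive density $f$ on $SO(m)$ satisfies $\E f\log f\leq\frac Cm\E f\sum_{i<j}(\partial_{ij}\log f)^2$. If $\phi$ is $\ell$-Lipschitz in the Frobenius norm, then $\log\E e^{t(\phi-\E\phi)}\leq Ct^2\ell^2/m$ for all $t$ \cite[Chapter 5]{Mec}.
\item[(T2)] The law $P*\calN(0,s^2)$ satisfies a logarithmic Sobolev inequality for each $s>0$ \cite{Zim}. Given $V$ with $\|V\|\leq B$, a row of $Z$ has the law of $V(U_i+\sigma g/B)+\sigma(I-VV^T/B^2)^{1/2}g'$, with $g,g'$ standard Gaussian. Hence, given $V$, an $\ell$-Lipschitz function of any number of rows deviates from its mean by $t$ with probability at most $2e^{-c't^2/\ell^2}$.
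\item[(T3)] If $G$ is standard Gaussian and independent of $M$, then $\frac{d}{dt}I(M;\sqrt tM+G)$ is half the minimum mean squared error for estimating $M$ from $\sqrt tM+G$ \cite{GSV}.
\item[(T4)] An $m\times r$ matrix with i.i.d.\ entries from $P$ or $\calN(0,1)$ has operator norm at most $C(\sqrt m+\sqrt r+t)$ with probability at least $1-2e^{-t^2}$ \cite{Ver}.
\end{itemize}

\section{Performance of PCA shrinkage}\label{sec:main}

\subsection{The phase transition}

In the following theorem, $\Xhat$ is the output of Algorithm \ref{alg}, and $\tau_c(\sigma-)$ denotes the left limit.

\begin{thm}\label{thm:main}
Suppose Assumption \ref{aspt} holds. Every sequence of dimensions $d\to\infty$ has a subsequence and a nondecreasing function $\tau_c:(0,\infty)\to(0,\infty)$ such that the following hold along the subsequence, for all $\sigma,\tau>0$ and $n=\lfloor\tau d\rfloor$.
\begin{itemize}
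\item[(a)] If $\tau<\tau_c(\sigma-)$, then $R(\Xhat)-R^*\to0$ and $\rho_n\to0$.
\item[(b)] If $\tau>\tau_c(\sigma)$, then $\liminf\,(\Rsp-R^*)>0$ and $\liminf\rho_n>0$.
\end{itemize}
\end{thm}

The two cases cover the $(\sigma,\tau)$ plane except for one monotone curve.

A natural attempt at part (a) is to replace the entries of $U$ by Gaussian ones, one at a time. Changing $U_{i\mu}$ moves $Z_i$ by a multiple of $v_\mu$, which is a displacement of order one. The Taylor remainders then add up to order $nr$, the order of the whole mutual information. By part (b), this loss is sometimes real. We will show that the remainders matter only if the data reveal the directions $v_\mu$.

The argument needs a notion of recovery that tolerates a little extra information. Define
\[
\theta_n=\frac1r\sup\Big\{\E\,\Theta(V,W):\ \|W\|\leq B,\ \ I(V;W\mid Z)\leq d^{3/2}\Big\},
\]
where $W$ ranges over random matrices of the same size as $V$, jointly distributed with $(V,Z)$. The proof uses Propositions \ref{prop:loo}--\ref{prop:sure} and Theorem \ref{thm:location}, which are established afterwards.

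\begin{proof}
\textbf{Distance from invariance.} Let $O$ be Haar distributed on $SO(n)$ and independent of everything else. Let $p$ and $\bar p$ be the densities of $Z$ and $OZ$, and put
\[
D_n=\KL(p\,\|\,\bar p)=h(OZ)-h(Z).
\]
The second equality holds because $\bar p$ is invariant. For the same reason, $\KL(p\|q)=\KL(p\|\bar p)+\KL(\bar p\|q)$ for every $SO(n)$-invariant density $q$. Therefore
\begin{equation}\label{eq:min}
D_n=\min\{\KL(p\,\|\,q):\ q\text{ is $SO(n)$-invariant}\}.
\end{equation}
Deleting a row preserves invariance, so $D_n$ is nondecreasing in $n$.

Since $P$ is symmetric and $V$ is left invariant, $\bar p$ is invariant under $O(n)\times O(d)$. It is the density of the data in the model with signal $OX$. The posterior mean in that model is $z+\sigma^2\nabla\log\bar p(z)$. This is a spectral estimator, because $\bar p$ depends only on the singular values. Every spectral estimator has the same risk in the two models, so $\Rsp$ is the Bayes risk for the signal $OX$. The posterior mean in the original model is $z+\sigma^2\nabla\log p(z)$. Writing $s=\nabla\log(p/\bar p)(Z)$, Pythagoras' identity and (T3) give
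\begin{equation}\label{eq:gap}
\Rsp-R^*=\frac{\sigma^4}{nd}\E\|s\|_F^2,\qquad -\frac{dD_n}{d\sigma}=\frac{nd}{\sigma^3}(\Rsp-R^*).
\end{equation}

Define the \emph{rotation score} $S_{ij}$ as the derivative of $\log p$ at $Z$ along the rotation of rows $i$ and $j$. Apply (T1) to $O\mapsto p(Oz)/\bar p(z)$ and integrate over $z\sim\bar p$. This yields
\begin{equation}\label{eq:lsi}
D_n\leq\frac Cn\sum_{i<j}\E S_{ij}^2 .
\end{equation}

We use \eqref{eq:lsi} in two ways. First, $S_{ij}=\ip{Z_i}{s_j}-\ip{Z_j}{s_i}$, so $\sum_{i<j}S_{ij}^2\leq2\|Z\|^2\|s\|_F^2$. Both posterior means have Frobenius norm $O(d)$ almost surely, and hence so does $s$. By (T4) and \eqref{eq:gap},
\begin{equation}\label{eq:Dgap}
D_n\leq C'd^2(\Rsp-R^*)+o(1).
\end{equation}
Second, the rows are exchangeable, so $D_n\leq Cn\,\E S_{12}^2$. Apply Proposition \ref{prop:loo}(a), with $\calF$ equal to the other $n-2$ rows. The matrix $V'$ there satisfies $I(V;V'\mid\calF)=O(d)$, so it is admissible in the definition of $\theta_{n-2}$. Thus
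\begin{equation}\label{eq:Dtheta}
D_n\leq C'd^2\,\theta_{n-2}.
\end{equation}

\textbf{The threshold.} We have $0\leq\Rsp-R^*\leq\sigma^2$. By \eqref{eq:gap} and \eqref{eq:Dgap}, the functions $\sigma\mapsto D_n/d^2$ are nonincreasing, and they are uniformly bounded and uniformly Lipschitz on compact subsets of $(0,\infty)$. Choose a subsequence along which they converge for all $\sigma$ and all rational $\tau$. Let $\tau_c(\sigma)$ be the supremum of the rational $\tau$ for which the limit is zero. This function is nondecreasing. It is positive and finite by Theorem \ref{thm:location}.

\textbf{Part (b).} Choose a rational $\tau'\in(\tau_c(\sigma),\tau)$ and put $n'=\lfloor\tau'd\rfloor$. Then $D_n\geq D_{n'}\geq c'd^2$ for large $d$. The claim on $\Rsp-R^*$ follows from \eqref{eq:Dgap}. By \eqref{eq:Dtheta}, $\liminf\theta_{n'-2}>0$. Proposition \ref{prop:test}(b), with $n-n'+2$ held-out rows, gives $\liminf\rho_n>0$.

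\textbf{Part (a).} There are $\sigma_0<\sigma$ and $\tau'>\tau$ such that $D_{\lfloor\tau'd\rfloor}=o(d^2)$ at noise level $\sigma_0$. The same then holds at every larger noise level and for every smaller number of rows. Proposition \ref{prop:test}(a) gives $\theta_n\to0$.

Take any estimates $\tilde v_1,\ldots,\tilde v_r$. Let $J$ record, for each $\mu$, the index $\nu$ maximizing $|\ip{v_\mu}{\tilde v_\nu}|$ and the sign of this inner product. Its entropy is at most $r\log(2r)$, so $W=\E[V\mid Z,J]$ is admissible for $\theta_n$. By conditioning and Jensen's inequality,
\[
\E\frac1r\sum_\mu\max_\nu|\ip{v_\mu}{\tilde v_\nu}|
\leq\Big(\E\frac1r\sum_\mu\|w_\mu\|^2\Big)^{1/2}
=\Big(\E\frac1r\sum_\mu\ip{v_\mu}{w_\mu}\Big)^{1/2}\leq\theta_n^{1/(2k)}.
\]
Hence $\rho_n\to0$.

By \eqref{eq:gap}, the integral of $\Rsp-R^*$ over noise levels in $[\sigma_0,\sigma]$ tends to zero. So there are levels $\sigma'=\sigma'_d\leq\sigma$ with $\sigma'\to\sigma$ at which $\Rsp-R^*\to0$. The Bayes risk increases with the noise level, so $\Rsp(\sigma')\leq R^*(\sigma)+o(1)$. Proposition \ref{prop:sure} with $X'=X$ now gives $R(\Xhat)\leq R^*+o(1)$.
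\end{proof}

\subsection{Leave-one-out and leave-two-out bounds}

We now set aside one or two rows and ask how non-Gaussian they look given all other information. The answer is controlled by the overlap between two posterior samples of $V$. Part (a) below was used in \eqref{eq:Dtheta}, and part (b) is used in Section \ref{sec:location}.

\begin{prop}\label{prop:loo}
Let $V$ be a random matrix with $r$ columns of norm at most $B$, and let $\calF$ be any observation jointly distributed with it. Let $Y=AV^T+N_0+N_1$ consist of one or two rows. Here $A$ has i.i.d.\ entries from $P$, the matrices $N_0,N_1$ have i.i.d.\ $\calN(0,\sigma^2/2)$ entries, and $A$, $N_0$, $N_1$ and $(V,\calF)$ are independent. Put $\calA=(A,Y-N_1)$, and let $V'$ be a conditionally independent copy of $V$ given $(\calF,\calA)$. Then
\begin{equation}\label{eq:advice}
I(V;\calA\mid\calF)\leq2B^2r/\sigma^2,
\end{equation}
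and the following hold with $K=C\sigma^{-2k}e^{C/\sigma^2}$.
\begin{itemize}
\item[(a)] If $Y$ has two rows, the rotation score $S$ of its conditional density given $\calF$ satisfies
\[
\E S^2\leq K\,\E\Theta(V,V').
\]
\item[(b)] If $Y$ has one row and $\Sigma=VV^T+\sigma^2I$ is determined by $\calF$, then
\[
\E\,\KL\big(\law(Y\mid\calF)\,\|\,\calN(0,\Sigma)\big)\leq K\,\E\Theta(V,V').
\]
\end{itemize}
\end{prop}

The idea is to write the effect of changing one coefficient as a reweighting of the noise $N_1$. This noise is independent of both posterior samples, so it can be integrated out exactly.

\begin{proof}
Given $A$, the matrix $Y-N_1$ is the output of a Gaussian channel with input $AV^T$ and noise variance $\sigma^2/2$. It carries at most $\E\|AV^T\|_F^2/\sigma^2$ nats, which gives \eqref{eq:advice}.

Let $a_\mu$ be the $\mu$-th column of $A$. Replacing $a_\mu$ by $x$ shifts $Y$ by $\Delta_\mu(x)=(x-a_\mu)v_\mu^T$. Define
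\[
\mathcal E(\Delta)=\exp\big((2\ip{N_1}{\Delta}-\|\Delta\|_F^2)/\sigma^2\big).
\]
For shifts $\Delta,\Delta'$ that do not involve $N_1$, Gaussian integration over $N_1$ gives
\begin{equation}\label{eq:shift}
\E_{N_1}\phi(Y+\Delta)=\E_{N_1}[\phi(Y)\mathcal E(\Delta)],\qquad
\E_{N_1}[\mathcal E(\Delta)\mathcal E(\Delta')]=e^{2\ip{\Delta}{\Delta'}/\sigma^2}.
\end{equation}
Below, $\phi$ is a test function that may depend on $\calF$. It is smooth and compactly supported in $Y$, with uniformly bounded values and gradient. We write $Q_{\mu\nu}=\ip{v_\mu}{v'_\nu}$, so $|Q_{\mu\nu}|\leq B^2$.

\textbf{Case 1: two rows.} Let $O_t$ be the planar rotation by the angle $t$. For a smooth function $f$ on $\reals^2$, define
\[
\calT f=\frac{d}{dt}\Big|_{t=0}\int f(O_tx)\,P^{\otimes2}(dx).
\]
The moments of $P$ of order less than $k$ are Gaussian, and the Gaussian law is rotation invariant. So $\calT$ vanishes on polynomials of degree less than $k$. We write $\calT_x$ to indicate the variable on which it acts.

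The noise is rotation invariant. Hence, given $(V,\calF)$, rotating $Y$ has the same effect on its law as rotating all the $a_\mu$. Differentiating one column at a time and using \eqref{eq:shift}, we get
\[
\frac{d}{dt}\Big|_{t=0}\E\phi(O_tY)=\sum_\mu\E\,\calT_x\phi(Y+\Delta_\mu(x))=\E\Big[\phi(Y)\sum_\mu\chi_\mu\Big],
\qquad \chi_\mu=\calT_x\mathcal E(\Delta_\mu(x)).
\]
By a change of variables, the left side is $-\E[\phi(Y)S]$. Therefore $S=-\E[\sum_\mu\chi_\mu\mid Y,\calF]$.

The pair $(Y,\calF)$ is a function of $(\calF,\calA,N_1)$, and $N_1$ is independent of $(V,\calF,\calA)$. We take $V'$ independent of $N_1$ as well, and define $\chi'_\nu$ with $V'$ in place of $V$. Then
\[
\E S^2\leq\E\Big(\E\Big[\sum_\mu\chi_\mu\,\Big|\,\calF,\calA,N_1\Big]\Big)^2=\sum_{\mu,\nu}\E[\chi_\mu\chi'_\nu].
\]
By \eqref{eq:shift},
\begin{equation}\label{eq:kernel}
\E_{N_1}[\chi_\mu\chi'_\nu]=\calT_x\calT_{x'}\exp\big(2Q_{\mu\nu}\ip{x-a_\mu}{x'-a_\nu}/\sigma^2\big).
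\end{equation}
Expand the exponential. The terms of degree $j<k$ vanish. Since $P$ has bounded support, $|\calT_x\calT_{x'}\ip{x-a_\mu}{x'-a_\nu}^j|\leq C^j$. So \eqref{eq:kernel} is at most $\sum_{j\geq k}(C|Q_{\mu\nu}|/\sigma^2)^j/j!\leq KQ_{\mu\nu}^k$. Summing over $\mu,\nu$ proves (a).

\textbf{Case 2: one row.} Regard $Y$ as a vector, and now let $\calT f=\int(xf(x)-f'(x))P(dx)$. This functional vanishes on polynomials of degree less than $k-1$. Define $\chi_\mu$ as before. For a vector-valued $\phi$, Gaussian integration by parts in the noise gives
\[
\E[\ip{Y}{\phi}-\tr(\Sigma\nabla\phi)]=\sum_\mu\E\,\calT_x\ip{v_\mu}{\phi(Y+\Delta_\mu(x))}=\E\Big\langle\phi,\sum_\mu\chi_\mu v_\mu\Big\rangle .
\]
Let $\psi$ be the logarithm of the density of $\law(Y\mid\calF)$ with respect to $\calN(0,\Sigma)$. The left side equals $\E\ip{\phi}{\Sigma\nabla\psi}$, so $\Sigma\nabla\psi(Y)=\E[\sum_\mu\chi_\mu v_\mu\mid Y,\calF]$. Arguing as in Case 1,
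\[
\E\|\Sigma\nabla\psi\|^2\leq\sum_{\mu,\nu}\E[Q_{\mu\nu}\chi_\mu\chi'_\nu]
\leq\E\sum_{\mu,\nu}|Q_{\mu\nu}|\sum_{j\geq k-1}\frac{(C|Q_{\mu\nu}|/\sigma^2)^j}{j!}\leq\sigma^2K\,\E\Theta(V,V').
\]
By the Gaussian logarithmic Sobolev inequality, the expected relative entropy is at most $\frac12\E\|\Sigma^{1/2}\nabla\psi\|^2$. Since $\Sigma\succeq\sigma^2I$, part (b) follows.
\end{proof}

\subsection{Testing candidate directions on held-out rows}

Inequality \eqref{eq:Dtheta} says that a lack of invariance implies overlap. The next result gives the converse. It also removes the extra information allowed in $\theta_n$. Both parts rest on the fact that the projection of a new row looks non-Gaussian exactly when its direction is correlated with some $v_\mu$.

\begin{prop}\label{prop:test}
Let $Z$ have $n\geq0$ rows, and let $m\asymp d$.
\begin{itemize}
\item[(a)] Uniformly over random $W$ with $\|W\|\leq B$, jointly distributed with $(V,Z)$,
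\[
D_{n+m}\geq\frac{c\,m^2r}{(m+d)(1+\sigma)^{2k}}\Big(\frac{\E\Theta(V,W)}{r}\Big)^2-I(V;W\mid Z)-o(d^2).
\]
\item[(b)] If $\liminf\theta_n>0$, then $\liminf\rho_{n+m}>0$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\bar\sigma=1+\sigma$. Let $Y$ consist of $m$ further rows, independent of $(Z,W)$ given $V$. For a law on $\reals$, let $\Gamma$ be its Wasserstein-$2$ distance to the set $\{\calN(0,s^2):s\geq0\}$. Define
\[
T(Y,W)=\sum_\nu\Gamma\Big(\frac1m\sum_{i=1}^m\delta_{\ip{Y_i}{w_\nu}}\Big),\qquad
\bar T(V,W)=\sum_\nu\Gamma\big(\law(\ip{Y_1}{w_\nu}\mid V,W)\big).
\]
The statistic $T$ is $B\sqrt{r/m}$-Lipschitz in $Y$. Empirical laws converge in expected Wasserstein-$2$ distance, uniformly over laws with bounded fourth moment. Therefore $\E[T\mid V,W]=\bar T+o(d)$ uniformly.

\textbf{The population statistic.} We claim that for each $\delta>0$ there is $C_\delta$, independent of $d$, with
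\begin{equation}\label{eq:Tbar}
c\,\bar\sigma^{1-k}\,\Theta(V,W)\leq\bar T(V,W)\leq\delta r+C_\delta\,\Theta(V,W).
\end{equation}
Fix $V$, $W$ and $\nu$, and let $\zeta=\ip{Y_1}{w_\nu}$. Its $L^{2k}$ norm is at most $C\bar\sigma$. Its $k$-th cumulant is that of $P$ multiplied by $\sum_\mu\ip{v_\mu}{w_\nu}^k$. Couple $\zeta$ with a centered Gaussian $\gamma$ at $L^2$ distance $\Gamma$. Since $\Gamma\leq\|\zeta\|_{L^2}$, the $L^{2k}$ norm of $\gamma$ is also at most $C\bar\sigma$. By Cauchy--Schwarz, $|\E\zeta^j-\E\gamma^j|\leq C\bar\sigma^{j-1}\Gamma$ for $j\leq k$. Expressing cumulants through moments, we see that the $k$-th cumulant of $\zeta$ is at most $C\bar\sigma^{k-1}\Gamma$ in absolute value. Summing over $\nu$ gives the left inequality.

By Lindeberg's theorem, there is $\eta>0$ such that $\Gamma\leq\delta$ whenever $\max_\mu|\ip{v_\mu}{w_\nu}|\leq\eta$. Otherwise $\Gamma\leq C\bar\sigma\leq C\bar\sigma\eta^{-k}\sum_\mu\ip{v_\mu}{w_\nu}^k$. This gives the right inequality.

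\textbf{Part (a).} Let $O$ be an independent Haar matrix in $SO(m)$, and put
\[
D'=\KL\big(\law(Y,Z,W)\,\|\,\law(OY,Z,W)\big)=h(OY\mid Z,W)-h(Y\mid Z,W).
\]
Conditioning reduces entropy, so
\begin{equation}\label{eq:Dprime}
D'\leq h(OY\mid Z)-h(Y\mid Z)+I(Y;W\mid Z)\leq D_{n+m}+I(V;W\mid Z).
\end{equation}
The last step uses data processing and the analogue of \eqref{eq:min} for the subgroup $SO(m)$ of $SO(n+m)$.

Let $\mathcal G$ be the event $\|Y\|\leq C\bar\sigma\sqrt{m+d}$. It is unchanged by rotations, and its complement has exponentially small probability by (T4). Fix $Y$ in $\mathcal G$. Each vector $OYw_\nu$ is uniform on a sphere of radius $O(\sqrt m)$, so the empirical law of its coordinates is asymptotically Gaussian. Thus $\E_OT(OY,W)=o(d)$. Moreover, $O\mapsto T(OY,W)$ is $B\|Y\|\sqrt{r/m}$-Lipschitz. The variational formula for relative entropy, (T1) and \eqref{eq:Tbar} give, for $t\geq0$,
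\begin{align*}
D'&\geq t\,\E[T(Y,W)1_{\mathcal G}]-\log\E e^{tT(OY,W)1_{\mathcal G}}\\
&\geq t\big(c\,\bar\sigma^{1-k}\E\Theta(V,W)-o(d)\big)-Ct^2\bar\sigma^2(m+d)r/m^2 .
\end{align*}
The optimal $t$ is $O(d)$. Inserting it and using \eqref{eq:Dprime} proves (a).

\textbf{Part (b).} By \eqref{eq:thetamax}, there are $\epsilon>0$ and admissible matrices $W$ with $\Prob(\Theta(V,W)\geq\epsilon r)\geq\epsilon$ for large $d$. Let $W^*$ be drawn from $\law(W\mid Z)$, independently of $V$ given $Z$. Put $\pi=\Prob(\Theta(V,W^*)\geq\epsilon r\mid V,Z)$, and consider the event
\[
\big\{\Theta(V,W)\geq\epsilon r,\ \ \pi<e^{-d^{7/4}}\big\}.
\]
With $W^*$ in place of $W$, its probability is at most $e^{-d^{7/4}}$. The relative entropy between the laws of $(V,Z,W)$ and $(V,Z,W^*)$ is $I(V;W\mid Z)\leq d^{3/2}$. By data processing, the event has probability at most $(d^{3/2}+\log2)/d^{7/4}=o(1)$. Hence $\pi\geq e^{-d^{7/4}}$ with probability at least $\epsilon-o(1)$.

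Draw a list of $\lceil e^{2d^{7/4}}\rceil$ independent candidates from $\law(W\mid Z)$. This uses only $Z$. With probability at least $\epsilon-o(1)$, some candidate has overlap at least $\epsilon r$ with $V$. By (T2), each candidate has $|T-\bar T|\leq\eta r$ except with probability $2e^{-c'\eta^2d^2}$, for any fixed $\eta>0$. By a union bound, this holds for the whole list with probability tending to one.

Let $\tilde W$ be the candidate maximizing $T(Y,\cdot)$. Taking $\eta$ small and using both sides of \eqref{eq:Tbar}, we find that $\Theta(V,\tilde W)/r$ is bounded below with probability at least $\epsilon-o(1)$. By \eqref{eq:thetamax}, the normalized columns of $\tilde W$ achieve a correlation bounded away from zero. The auxiliary randomness can be fixed at a favorable value, which proves (b).
\end{proof}

\subsection{Stability of the shrinkage rule}

The last ingredient says that Algorithm \ref{alg} is as good as the best spectral estimator. This remains true if the competitor faces a slightly different signal and noise level.

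\begin{prop}\label{prop:sure}
Let $X,X'$ be random $n\times d$ matrices with $\E\|X\|^4+\E\|X'\|^4=O(d^2)$. Suppose their ordered singular values can be coupled so that the expected sum of squared differences is $o(d^2)$, and let $\sigma'\to\sigma$. Then the risk of Algorithm \ref{alg} for signal $X$ and noise level $\sigma$ is at most $\Rsp(X',\sigma')+o(1)$, where $\Rsp(X',\sigma')$ is the best spectral risk for signal $X'$ and noise level $\sigma'$.
\end{prop}

The proof is in Appendix \ref{app:sure}.

\section{Lower and upper bounds for the threshold}\label{sec:location}

We now show that both phases are nonempty, and find the order of the sample size that separates them.

\begin{thm}\label{thm:location}
Suppose Assumption \ref{aspt} holds. If $\tau\leq c\sigma^{2k}e^{-C/\sigma^2}$, then $D_n=O(d^{3/2})$. If $\tau\geq C(1+\sigma)^{2k}$, then $\liminf D_n/d^2>0$. Consequently, for every subsequence in Theorem \ref{thm:main},
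\[
c\,\sigma^{2k}e^{-C/\sigma^2}\leq\tau_c(\sigma)\leq C(1+\sigma)^{2k}.
\]
\end{thm}

When $\tau$ lies outside these bounds, the conclusions of Theorem \ref{thm:main} hold along the full sequence. For Rademacher coefficients and $\sigma\geq1$, for example, PCA shrinkage is asymptotically Bayes-optimal if $n\leq c\sigma^8d$, and no spectral estimator is if $n\geq C\sigma^8d$.

For the lower bound, note that $\Theta(V,V')$ is the inner product of the tensors $\sum_\mu v_\mu^{\otimes k}$ and $\sum_\nu v_\nu'^{\otimes k}$. Proposition \ref{prop:loo}(b) therefore lets us trade each row for a noisy observation of this tensor. Once all rows are traded, a second moment bound applies.

\begin{proof}
\textbf{Upper bound.} The set $\{W:\|W\|\leq B\}$ lies in a Frobenius ball of radius $B\sqrt r$. It therefore has a net with at most $e^{Cdr}$ points and Frobenius mesh $\sqrt r/(2B^2)$. Let $W$ be the point of the net nearest to $V$. Then $I(V;W)\leq Cdr$ and $\sum_\mu\ip{v_\mu}{w_\mu}\geq r/(2B)$. By Jensen's inequality, $\Theta(V,W)\geq r(2B)^{-k}$. Proposition \ref{prop:test}(a), with all $n\geq d$ rows held out, gives
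\[
D_n\geq c\,nr(1+\sigma)^{-2k}-Cdr-o(d^2).
\]

\textbf{Trading rows for a tensor.} Let $O$ be an independent Haar matrix in $SO(r)$, and put $V_0=VO$. By right invariance, $O$ is independent of $V_0$. Also $V=V_0O^T$, and $V_0$ determines $\Sigma=VV^T+\sigma^2I$. Let $M=\sum_\mu v_\mu^{\otimes k}$ and $H_t=\sqrt tM+G$, where $G$ is an independent standard Gaussian tensor. Define
\[
\Phi(i,t)=\E\,\KL\Big(\law(Z_1,\ldots,Z_i,H_t\mid V_0)\ \Big\|\ \calN(0,\Sigma)^{\otimes i}\otimes\law(G)\Big).
\]
The law $\calN(0,\Sigma)^{\otimes n}$ is invariant under rotations of the rows. So \eqref{eq:min} and convexity give $D_n\leq\Phi(n,0)$.

Write $\calF_i=(V_0,Z_1,\ldots,Z_i)$. Let $\calA$ be the variable of Proposition \ref{prop:loo} for the row $Z_{i+1}$, and put
\[
q_i(t)=\E\big\|\E[M\mid\calF_i,H_t]\big\|^2,\qquad
e_i(t)=\E\big\|\E[M\mid\calF_i,H_t,\calA]\big\|^2-q_i(t)\geq0 .
\]
The function $q_i$ is nondecreasing. Since $\Phi(i,t)-\Phi(i,0)=\frac t2\E\|M\|^2-I(M;H_t\mid\calF_i)$, fact (T3) gives $\partial_t\Phi(i,t)=q_i(t)/2$. By (T3) and \eqref{eq:advice}, for every $t$,
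\begin{align}
\frac12\int_0^te_i(s)\,ds&=I(M;H_t\mid\calF_i)-I(M;H_t\mid\calF_i,\calA)\nonumber\\
&=I(H_t;\calA\mid\calF_i)\leq I(V;\calA\mid\calF_i)\leq2B^2r/\sigma^2 .\label{eq:e}
\end{align}
The chain rule and Proposition \ref{prop:loo}(b), with $\calF=(\calF_i,H_t)$, give
\[
\Phi(i+1,t)\leq\Phi(i,t)+Kq_i(t)+Ke_i(t)\leq\Phi(i,t+2K)+Ke_i(t).
\]
Iterating, we obtain for every $t\geq0$
\[
\Phi(n,0)\leq\Phi(n,t)\leq\Phi(0,t+2Kn)+K\sum_{i=0}^{n-1}e_i\big(t+2K(n-1-i)\big).
\]
Average over $t\in[0,Kn]$ and use \eqref{eq:e}. The result is
\begin{equation}\label{eq:trade}
D_n\leq\Phi(0,3Kn)+4B^2r/\sigma^2 .
\end{equation}

\textbf{The tensor model.} Now let $V'$ be a conditionally independent copy of $V$ given $V_0$ alone. Bounding relative entropy by the logarithm of the second moment of the likelihood ratio, we have
\[
\Phi(0,t)\leq\E\log\E\big[e^{t\Theta(V,V')}\mid V_0\big].
\]
Condition on $V_0$ and $V'$. Then $Q=V^TV'=OV_0^TV'$ is a $B^2$-Lipschitz function of the Haar matrix $O$. Put $\eta=r^{-1/4}$ and
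\[
\phi(O)=\Big(\sum_{\mu,\nu}(|Q_{\mu\nu}|-\eta)_+^2\Big)^{1/2}.
\]
This function is also $B^2$-Lipschitz. Each $Q_{\mu\nu}$ has mean zero, so (T1) gives $\E\phi^2\leq Cr^2e^{-c\sqrt r}$. A second application of (T1) gives $\E e^{cr\phi^2}\leq C$. Splitting the entries according to whether $|Q_{\mu\nu}|\leq2\eta$, we get
\[
\Theta(V,V')\leq(2\eta)^{k-2}\|Q\|_F^2+C\phi^2\leq C\sqrt r+C\phi^2 .
\]
Hence $\Phi(0,t)\leq Cr^{3/2}$ for $t\leq cr$. By \eqref{eq:trade}, $D_n=O(d^{3/2})$ whenever $3Kn\leq cr$. Since $K=C\sigma^{-2k}e^{C/\sigma^2}$, this is the claim.
\end{proof}

\section{Applications}

\subsection{Uniform error}\label{sec:uniform}

Downstream tasks such as clustering need every data point to be accurate, and not only the average \cite{TWW}. For Algorithm \ref{alg} the two criteria agree to leading order.

\begin{prop}\label{prop:uniform}
Under Assumption \ref{aspt}, $\E\err{\Xhat-X}^2/d=R(\Xhat)+o(1)$. Hence, in case (a) of Theorem \ref{thm:main},
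\[
\frac1d\,\E\err{\Xhat-X}^2=\inf_{\tilde X}\frac1d\,\E\err{\tilde X-X}^2+o(1)=R^*+o(1),
\]
where the infimum is over all estimators.
\end{prop}

The proof is in Appendix \ref{app:uniform}.

\subsection{Symmetric matrix factorization}\label{sec:sym}

We finally turn to the model of \cite{BCKO,Sem}, in which a Gram matrix is observed in noise:
\begin{equation}\label{eq:sym}
Z=X+E\in\reals^{n\times n},\qquad X=UU^T/\sqrt r,\qquad n=\lfloor\tau r\rfloor .
\end{equation}
Here $U$ is as in Assumption \ref{aspt}. The noise is symmetric, with independent entries $E_{ij}\sim\calN(0,\sigma^2(1+\delta_{ij}))$ for $i\leq j$. We put $d=r$ and $V=U/\sqrt r$, so that $\rho_n$ measures recovery of the columns of $U$. Spectral estimators and Algorithm \ref{alg} now act on eigenvalues, and the functions in $\calL$ need not be odd. On symmetric matrices we replace the Frobenius inner product by $\frac12\tr(AA')$, for which $E$ is isotropic with variance $\sigma^2$.

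Let $s_P^2$ be the smallest constant with $\E e^{txx'}\leq e^{s_P^2t^2/2}$ for all $t$, where $x,x'\sim P$ are independent.

\begin{thm}\label{thm:sym}
The conclusions of Theorem \ref{thm:main} hold for model \eqref{eq:sym}, with
\[
\sigma^2/s_P^2\leq\tau_c(\sigma)\leq C(1+\sigma)^{2k}.
\]
In case (a), $R^*$ differs by $o(1)$ from the Bayes risk of the model in which $U$ is standard Gaussian.
\end{thm}

The signal-to-noise ratio used in \cite{BCKO} is $\lambda=\tau/\sigma^2$. Rademacher factors have $s_P=1$. For them, the denoising phase therefore contains all $\lambda<1$, at every ratio of rank to dimension. The proof is in Appendix \ref{app:sym}.

\begin{thebibliography}{99}

\bibitem{ACP} F. Andersson, M. Carlsson and K.-M. Perfekt. Operator-Lipschitz estimates for the singular value functional calculus. \emph{Proc. Amer. Math. Soc.}, 144, 2016.

\bibitem{AY} A. Auddy and M. Yuan. Large-dimensional independent component analysis: statistical optimality and computational tractability. \emph{Ann. Stat.}, 53, 2025.

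\bibitem{BNR} A. S. Bandeira, J. Niles-Weed and P. Rigollet. Optimal rates of estimation for multi-reference alignment. \emph{Math. Stat. Learn.}, 2, 2019.

\bibitem{BCKO} J. Barbier, F. Camilli, J. Ko and K. Okajima. Phase diagram of extensive-rank symmetric matrix factorization beyond rotational invariance. \emph{Phys. Rev. X}, 15, 2025.

\bibitem{BKR} J. Barbier, J. Ko and A. A. Rahman. A multiscale cavity method for sublinear-rank symmetric matrix factorization. arXiv:2403.07189, 2024.

\bibitem{BZ} P. C. Bellec and C.-H. Zhang. Second-order Stein: SURE for SURE and other applications in high-dimensional inference. \emph{Ann. Stat.}, 49, 2021.

\bibitem{BGN} F. Benaych-Georges and R. R. Nadakuditi. The singular values and vectors of low rank perturbations of large rectangular random matrices. \emph{J. Multivariate Anal.}, 111, 2012.

\bibitem{BABP} J. Bun, R. Allez, J.-P. Bouchaud and M. Potters. Rotational invariant estimator for general noisy matrices. \emph{IEEE Trans. Inf. Theory}, 62, 2016.

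\bibitem{CZ} T. T. Cai and A. Zhang. Rate-optimal perturbation bounds for singular subspaces with applications to high-dimensional statistics. \emph{Ann. Stat.}, 46, 2018.

\bibitem{CST} E. J. Cand\`es, C. A. Sing-Long and J. D. Trzasko. Unbiased risk estimates for singular value thresholding and spectral estimators. \emph{IEEE Trans. Signal Process.}, 61, 2013.

\bibitem{DF} P. Diaconis and D. Freedman. Asymptotics of graphical projection pursuit. \emph{Ann. Stat.}, 12, 1984.

\bibitem{GD} M. Gavish and D. L. Donoho. Optimal shrinkage of singular values. \emph{IEEE Trans. Inf. Theory}, 63, 2017.

\bibitem{Gue} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.}, 233, 2003.

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inf. Theory}, 51, 2005.

\bibitem{HCMZY} Z. He, Q. Chen, J. Ma, H. Zhang and X. Yuan. Extensive-rank matrix denoising under i.i.d.\ non-Gaussian noise. arXiv:2611.29179, 2026.

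\bibitem{KKMSZ} Y. Kabashima, F. Krzakala, M. M\'ezard, A. Sakata and L. Zdeborov\'a. Phase transitions and sample complexity in Bayes-optimal matrix factorization. \emph{IEEE Trans. Inf. Theory}, 62, 2016.

\bibitem{LM} M. Lelarge and L. Miolane. Fundamental limits of symmetric low-rank matrix estimation. \emph{Probab. Theory Related Fields}, 173, 2019.

\bibitem{MKMZ} A. Maillard, F. Krzakala, M. M\'ezard and L. Zdeborov\'a. Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising. \emph{J. Stat. Mech.}, 2022.

\bibitem{MP} V. A. Marchenko and L. A. Pastur. Distribution of eigenvalues for some sets of random matrices. \emph{Mat. Sb.}, 72, 1967.

\bibitem{Mec} E. S. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.

\bibitem{Mio} L. Miolane. Fundamental limits of low-rank matrix estimation: the non-symmetric case. arXiv:1702.00473, 2017.

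\bibitem{Nad} R. R. Nadakuditi. OptShrink: an algorithm for improved low-rank signal matrix denoising by optimal, data-driven singular value shrinkage. \emph{IEEE Trans. Inf. Theory}, 60, 2014.

\bibitem{PWBM} A. Perry, A. S. Wein, A. S. Bandeira and A. Moitra. Optimality and sub-optimality of PCA I: spiked random matrix models. \emph{Ann. Stat.}, 46, 2018.

\bibitem{PBM} F. Pourkamali, J. Barbier and N. Macris. Matrix inference in growing rank regimes. \emph{IEEE Trans. Inf. Theory}, 70, 2024.

\bibitem{Sem} G. Semerjian. Matrix denoising: Bayes-optimal estimators via low-degree polynomials. \emph{J. Stat. Phys.}, 191, 2024.

\bibitem{TWW} X. T. Tong, W. Wang and Y. Wang. Uniform error bound for PCA matrix denoising. arXiv:2306.12690, 2023.

\bibitem{TEKMZ} E. Troiani, V. Erba, F. Krzakala, A. Maillard and L. Zdeborov\'a. Optimal denoising of rotationally invariant rectangular matrices. \emph{Mathematical and Scientific Machine Learning}, 2022.

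\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{Zim} D. Zimmermann. Logarithmic Sobolev inequalities for mollified compactly supported measures. \emph{J. Funct. Anal.}, 265, 2013.

\end{thebibliography}

\appendix

\section{Proof of Proposition \ref{prop:sure}}\label{app:sure}

If $f$ is odd and $\ell$-Lipschitz, then $Z\mapsto f[Z]$ is $\ell$-Lipschitz in the Frobenius norm \cite{ACP}. The same holds for the eigenvalue calculus on symmetric matrices, without oddness. Risks of spectral estimators depend on the signal only through its singular values. We may therefore take $X$ and $X'$ diagonal, with $\E\|X-X'\|_F^2=o(d^2)$. Using the same standard Gaussian matrix in both models, the data $Z$ and $Z'$ satisfy $\E\|Z-Z'\|_F^2=o(d^2)$.

\textbf{The best spectral rule is almost Lipschitz.} Let $F$ be the posterior mean when $X'$ is multiplied by independent Haar matrices on both sides. As in the proof of Theorem \ref{thm:main}, it is spectral and has risk $\Rsp(X',\sigma')$. Its Jacobian is the posterior covariance divided by $\sigma'^2$. So the Jacobian is positive semidefinite, and $\E\dv F(Z')\leq nd$. Write
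\[
Z'=\sqrt d\sum_j\lambda_j\hat u_j\hat v_j^T,\qquad F(Z')=\sqrt d\sum_jg_j\hat u_j\hat v_j^T,\qquad g_*=\max_j|g_j|.
\]
By Jensen's inequality, $\E g_*^4=O(1)$. Differentiating $F(O_1Z'O_2)=O_1F(Z')O_2$ shows that, for $j<l$, the mutually orthogonal matrices $\hat u_j\hat v_l^T\pm\hat u_l\hat v_j^T$ are eigenvectors of the Jacobian. Their eigenvalues are $(g_j\mp g_l)/(\lambda_j\mp\lambda_l)$. These quotients are thus nonnegative, and their sum is at most $\dv F$. Also $g_j\geq0$, because $F$ is a monotone map and flipping the sign of $\lambda_j$ flips only $g_j$.

Add the pairs $(-\lambda_j,-g_j)$ to the list of pairs $(\lambda_j,g_j)$. Along the extended list, $g$ is nondecreasing in $\lambda$. For an interval $J$, let $\bar g_J$ be the average of the $g_j$ with $\lambda_j\in J$, or zero if there are none. Partition $\reals$ into intervals of length $\eta$, and let $J(j)$ be the one containing $\lambda_j$. Then
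\begin{equation}\label{eq:bins}
\sum_j|g_j-\bar g_{J(j)}|\leq2g_*\sqrt\eta\,d+\frac{4\eta\dv F+C'g_*d}{\sqrt\eta\,d}.
\end{equation}
The first term covers intervals with at most $\sqrt\eta\,d$ points, since the oscillations of $g$ over the intervals add up to at most $2g_*$. In the other intervals, $|g_j-\bar g_{J(j)}|$ is at most $(\sqrt\eta\,d)^{-1}\sum_{l:\lambda_l\in J(j)}|g_j-g_l|$. Each difference is at most $\eta$ times one of the quotients above, except for the $O(d)$ pairs with $\lambda_l=-\lambda_j$. This gives the second term.

Define $f(x)=\eta^{-1}\int_{x-\eta}^x\bar g_{(a,a+\eta)}\,da$. This function is odd, bounded by $g_*$, and $2g_*/\eta$-Lipschitz. Averaging over translations of the partition shows that \eqref{eq:bins} also bounds $\sum_j|g_j-f(\lambda_j)|$. On the event that $g_*$ exceeds a constant $g_0$, replace $f$ by zero. We obtain
\[
d^{-2}\,\E\|f[Z']-F(Z')\|_F^2\leq C'g_0\sqrt\eta+C'g_0^{-2}+o(1).
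\]
Given $\delta>0$, choose $g_0$ large and then $\eta$ small. The function $f$ is random, but its size and Lipschitz constant are bounded independently of $d$. Passing from $(Z',X')$ to $(Z,X)$ therefore costs $o(1)$ in risk. So does rounding $f$ to an element of $\calL$. Hence
\begin{equation}\label{eq:oracle}
\frac1{nd}\,\E\min_{f\in\calL}\|f[Z]-X\|_F^2\leq\Rsp(X',\sigma')+\delta+o(1).
\end{equation}
For symmetric matrices the argument is the same, with eigenvalues, only the quotients $(g_j-g_l)/(\lambda_j-\lambda_l)$, and no extension of the list.

\textbf{Selection.} Up to a term that does not depend on $f$, the loss $\|f[Z]-X\|_F^2$ equals the criterion in Algorithm \ref{alg} plus $2\zeta_f$, where $\zeta_f=\ip{f[Z]}{E}-\sigma^2\dv f[Z]$. The second-order Stein formula \cite{BZ} gives
\[
\E\zeta_f^2\leq\sigma^2\E\|f[Z]\|_F^2+\sigma^4\E\|\nabla f[Z]\|_F^2=O(L^4d^2).
\]
Since $|\calL|=d^{o(1)}$, we get $\E\max_f|\zeta_f|=o(d^2)$. So $R(\Xhat)$ exceeds the left side of \eqref{eq:oracle} by $o(1)$. As $\delta$ is arbitrary, the proposition follows. \qed

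\section{Proofs for the applications}

\subsection{Proof of Proposition \ref{prop:uniform}}\label{app:uniform}

Fix $f\in\calL$ and condition on $V$. The errors $\epsilon_i=\|f[Z]_i-X_i\|/\sqrt d$ all have the same law, and they are at most $L+C$.

Given $U_i$ as well, $\epsilon_i$ is a $2L^2/\sqrt d$-Lipschitz function of $\xi_i$ and the other rows of $Z$. By (T2) and Gaussian concentration, it is within $L^2d^{-1/8}$ of its conditional mean, except with probability $C'e^{-c'd^{3/4}}$. This conditional mean is a $CL^2/\sqrt d$-Lipschitz function of $U_i$. Changing $r^{3/4}$ coordinates of $U_i$ thus moves it by at most $CL^2d^{-1/8}$. By concentration of product measures in Hamming distance, it is within this amount of its median, except with probability $Ce^{-c\sqrt d}$.

Take a union bound over $i\in[n]$ and $f\in\calL$. Except with probability $e^{-c'\sqrt d}$, every $f$ satisfies $\max_i\epsilon_i^2\leq\frac1n\sum_i\epsilon_i^2+CL^3d^{-1/8}$. Applying this to $\hat f$ proves the first claim. The second follows because every estimator satisfies $\E\err{\tilde X-X}^2/d\geq R(\tilde X)\geq R^*$. \qed

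\subsection{Proof of Theorem \ref{thm:sym}}\label{app:sym}

The group $SO(n)$ now acts by $Z\mapsto OZO^T$, and we define $D_n$ and $S_{ij}$ for this action. The proofs of \eqref{eq:min}--\eqref{eq:Dgap} and of the monotonicity of $D_n$ carry over. In \eqref{eq:Dgap}, we use $\sum_{i<j}S_{ij}^2\leq C\|Z\|^2\|s\|_F^2$ and the almost sure polynomial bound on $\|s\|_F$.

For $\tau$ in a bounded range, choose $B$ so that the columns of $V$ always have norm at most $B$, and $\|V\|\leq B$ except with probability $e^{-c'd}$. This is possible by (T4). The statistics $\Theta$ and $T$ have polynomially bounded moments, so the exceptional event contributes $o(1)$ to their expectations. It remains to check Propositions \ref{prop:loo}(a) and \ref{prop:test} in this model, and to prove the additional claims.

\textbf{Leaving two rows out.} Let $\calF$ be the principal submatrix of $Z$ without the indices $1$ and $2$, and let $V$ consist of the corresponding rows of $U/\sqrt r$. With $a_\mu=(U_{1\mu},U_{2\mu})^T$, the rest of the data is
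\[
Y=\sum_\mu\varphi_\mu(a_\mu)+\text{noise},\qquad \varphi_\mu(x)=\big(xv_\mu^T,\ xx^T/\sqrt r\big),
\]
where the second component is the $2\times2$ corner. Rotating the indices $1$ and $2$ again has the same effect on the law as rotating all the $a_\mu$. So the proof of Proposition \ref{prop:loo}(a) applies with $\Delta_\mu(x)=\varphi_\mu(x)-\varphi_\mu(a_\mu)$. The corner does not involve $V$, so \eqref{eq:advice} still holds.

Let $\beta(x,x')$ be the exponent in \eqref{eq:kernel}. It gains a term $\gamma(x,x')/r$, where $\gamma$ has bounded coefficients and degree two in each variable. Write
\[
e^{\beta+\gamma/r}=e^\beta+\frac\gamma r+\frac\gamma r(e^\beta-1)+O(r^{-2}),
\]
where the remainder bound also holds for derivatives on bounded sets. The functional $\calT$ annihilates the second term. The third term contributes $O(|Q_{\mu\nu}|/r)$. Since $\sum_{\mu,\nu}|Q_{\mu\nu}|/r\leq\|Q\|_F$ and $\E\|Q\|_F=O(\sqrt d)$, we get $\E S_{12}^2\leq C'\E\Theta(V,V')+O(\sqrt d)$. Taking $W=V'1_{\{\|V'\|\leq B\}}$ gives \eqref{eq:Dtheta} with an additional term $o(d^2)$, which does not affect its use.

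\textbf{Held-out rows.} When $m$ indices are added, the new off-diagonal block is $Y=U'V^T+E'$, with independent $U'$ and $E'$ as in \eqref{eq:model}. Conjugation by $\operatorname{diag}(I_n,O)$ fixes the old data and maps $Y$ to $OY$. Discarding the new $m\times m$ corner can only decrease relative entropy, so \eqref{eq:Dprime} holds. The rest of the proof of Proposition \ref{prop:test} is unchanged, with the recovered directions padded by $m$ zeros. The proof of Theorem \ref{thm:main} now applies.

For the upper bound on $\tau_c$, take $n=r$ old indices and let $W$ be the nearest net point, as in Theorem \ref{thm:location}. Since $\|V\|_F^2\geq r/2$ with probability tending to one, we get $D_{r+m}\geq c\,mr(1+\sigma)^{-2k}-Cr^2-o(r^2)$ for $m\geq r$.

\textbf{Lower bound on $\tau_c$.} By part (b), it suffices to show that $\rho_n\to0$ when $\lambda=\tau/\sigma^2<1/s_P^2$. Reveal all columns of $U$ except one, called $x$. What remains is the observation $xx^T/\sqrt r+E$. Let $\ell_x$ be its likelihood ratio against pure noise, and let $\E_0$ be expectation under pure noise. Then $\E_0[\ell_x\ell_{x'}]\leq\exp(\lambda\ip{x}{x'}^2/(2n))$.

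Fix $\epsilon>0$ and a unit vector $\tilde v$ computed from the data and the revealed columns. Let $\omega$ be the measure $\ell_x\,P^{\otimes n}(dx)$ restricted to $\{\ip{x}{\tilde v}\geq\epsilon\sqrt n\}$, and let $|\omega|$ be its total mass. We have
\[
\iint\ip{x}{x'}\,\omega(dx)\,\omega(dx')=\Big\|\int x\,\omega(dx)\Big\|^2\geq\epsilon^2n|\omega|^2 .
\]
Since $\ip{x}{x'}\leq Cn$, it follows that $|\omega|^2\leq C\epsilon^{-2}\,\omega^{\otimes2}(\ip{x}{x'}\geq\epsilon^2n/2)$. Therefore
\[
\Prob\big(\ip{x}{\tilde v}\geq\epsilon\sqrt n\big)^2=(\E_0|\omega|)^2\leq C\epsilon^{-2}\,\E\Big[e^{\lambda\ip{x}{x'}^2/(2n)}1_{\{\ip{x}{x'}\geq\epsilon^2n/2\}}\Big],
\]
where $x,x'\sim P^{\otimes n}$ are independent. As $\Prob(\ip{x}{x'}\geq t)\leq e^{-t^2/(2ns_P^2)}$ and $\lambda s_P^2<1$, the right side is exponentially small in $n$. A union bound over the $2r$ vectors $\pm\tilde v_\nu$ gives $\limsup\rho_n\leq\epsilon\sqrt\tau$. Hence $\rho_n\to0$.

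\textbf{Universality.} Let $R^*_G$ be the Bayes risk for Gaussian $U$. That model is rotationally invariant, so $R^*_G$ is also its best spectral risk. For both factor laws, the spectrum of $UU^T/r$ converges to the same Marchenko--Pastur law \cite{MP}. By (T4), the convergence holds in mean squared Wasserstein-$2$ distance. Proposition \ref{prop:sure}, applied in both directions, gives $\Rsp-R^*_G\to0$. In case (a) we also have $\Rsp-R^*\to0$, which completes the proof. \qed

\end{document}
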